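\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Hessian equations on singular varieties]
{Continuous solutions of Hessian equations on singular Hermitian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the complex $k$-Hessian equation, $2\le k\le n$, on every compact locally
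irreducible complex space with a Hermitian metric. For smooth data the solution is unique,
smooth on the regular part, and continuous across the singular set. Continuous solutions
exist for all densities in $L^p$, $p>n/k$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact connected reduced complex space of dimension $n\ge2$. We assume that
$X$ is locally irreducible, as normal spaces are, and put no other condition on its
singularities. A form on $X$ is smooth if it extends smoothly under local embeddings
$X\subset\C^N$. Let $\omega$ be a Hermitian metric on $X$, that is, a smooth $(1,1)$-form
with positive local extensions. Write $dd^c=\sqrt{-1}\p\bar\p$. For $2\le k\le n$ we study
the equation
\begin{equation}\label{eq}
\binom nk(\chi+dd^cu)^k\wedge\omega^{n-k}=e^{f+b}\omega^n,\qquad
\chi+dd^cu\in\Gamma_k,\qquad \sup u=0
\end{equation}
for a function $u$ and a real number $b$. The cone $\Gamma_k$ is recalled in Section 2, and
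$\chi$ is a smooth real $(1,1)$-form with $\chi-\delta\omega\in\Gamma_k$ on $X_\reg$ for
some $\delta>0$. The basic example is $\chi=\omega$.

For $k=n$ this is the Monge--Amp\`ere equation, solved on K\"ahler manifolds by Yau
\cite{Y} and on Hermitian manifolds by Tosatti--Weinkove \cite{TW}. On singular spaces,
bounded solutions were constructed by Eyssidieux--Guedj--Zeriahi \cite{EGZ} in the K\"ahler
case and by Guedj--Lu \cite{GL1} in the Hermitian case. Their continuity at singular points
is a separate and harder question. It was proved at isolated singularities in \cite{GGZ},
and on locally irreducible K\"ahler spaces by Cho--Choi \cite{CC}.

For $k<n$ and $X$ smooth, the K\"ahler case is due to Hou--Ma--Wu \cite{HMW} and
Dinew--Ko\l odziej \cite{DK}, and the Hermitian case to Zhang \cite{Z} and Sz\'ekelyhidi
\cite{Sz}. Ko\l odziej--Nguyen \cite{KN} then obtained continuous solutions for
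$e^f\in L^p$, $p>n/k$. Recent work gives H\"older estimates \cite{X}, a direct gradient
estimate \cite{GS} and Schauder estimates \cite{JLZ}. In \cite{GL2,PSWZ} the form $\chi$
may degenerate. In all these papers $\omega$ is a metric on a manifold. They do not apply
to a resolution of a singular space, because there $\omega$ degenerates, and $\omega$
defines both the operator and the cone.

We extend the theorem of \cite{Z,Sz} to singular spaces, with continuity at every point.

\begin{theorem}\label{main}
Let $X,\omega,\chi$ be as above and $2\le k\le n$. For every smooth function $f$ on $X$
there is exactly one pair $b\in\mathbb R$, $u\in C^0(X)\cap C^\infty(X_\reg)$ which solves
\eqref{eq} on $X_\reg$.
\end{theorem}

The density may be singular too. As in \cite{KN}, a continuous function is a weak solution
if on $X_\reg$ it is a locally uniform limit of smooth functions $u_j$ with
$\chi+dd^cu_j\in\Gamma_k$, for which the left side of \eqref{eq} converges weakly to the
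right side.

\begin{theorem}\label{general}
Let $0\le e^f\in L^p(\omega^n)$ with $p>n/k$ and $\int_X e^f\omega^n>0$.
\begin{enumerate}
\item[(a)] Equation \eqref{eq} has a weak solution $u\in C^0(X)$ for some $b\in\mathbb R$.
\item[(b)] Let $Z\supset X_\sing$ be a proper analytic subset. Suppose that $f$ is smooth
on $X\setminus Z$ and that $h=e^{f/k}$ satisfies
$h+|\p h|_\omega+|dd^ch|_\omega\le C\dist(\cdot,Z)^{-C}$. Then \eqref{eq} has exactly one
solution $(u,b)$ on $X\setminus Z$ with $u$ smooth and bounded, and $u$ extends
continuously to $X$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is the case $Z=X_\sing$ of (b). To our knowledge the continuity
statement is new for every $k<n$, even for isolated singularities of projective varieties.
Our proof of it is by contradiction and gives no explicit modulus of continuity.

Two hypotheses cannot be weakened. First, let $h=|z|^{-2}/\log(1/|z|)$ near a regular point.
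Then $e^f=h^k\in L^{n/k}$, but a solution satisfies $\Delta u\ge ch-C$, and it is unbounded
because $\int h|z|^{2-2n}=\infty$. Second, take a small smooth function $u$ on a Hermitian
manifold which is constant near each of two points, with different values. Identify the two
points. On the resulting locally reducible space, $u$ is a discontinuous solution with
$\chi=\omega$ and smooth $f$. It is the only bounded one, by Lemma \ref{unique}.

A bounded solution is found by adapting known methods on a resolution. We use barriers as
in \cite{GL1}, and the estimate of \cite{HMW,Z,Sz} with a singular weight in the manner of
Tsuji \cite{Ts}; see \cite{FLZZ} for related weighted estimates. As in \cite{GP}, the
weight absorbs the unbounded curvature.

The main difficulty is continuity. For $k=n$ one can follow Ko\l odziej \cite{K}, since
plurisubharmonic (psh) functions on a complex space can be approximated locally by smooth
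ones. No such approximation is available for $k<n$. We prove instead a comparison principle
at singular points (Theorem \ref{comparison}), by doubling variables as in the theory of
viscosity solutions \cite{CIL}. The obstacle is that the tangent spaces at two nearby points
may be far apart. We control their distance by Skoda potentials \cite{Sk} attached to the
conormal variety of $X$. The growth rate of these potentials is an integer, a version at a
given scale of the total polar multiplicity of L\^e--Teissier \cite{LT}. We show that if
comparison failed, this integer could always be lowered.

Section 2 contains preliminaries. Sections 3 and 4 give the zero and second order estimates
and produce the bounded solution. Section 5 develops the tools on analytic sets, and
Section 6 proves continuity.

\section{Preliminaries}

For a real $(1,1)$-form $\alpha=\sqrt{-1}\alpha_{i\bar j}dz^i\wedge d\bar z^j$ we write
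$\alpha(\xi)=\alpha_{i\bar j}\xi^i\bar\xi^j$. The letters $c,C$ denote positive constants
which may change from line to line.

\subsection{Elementary symmetric functions}
Let $\sigma_j(A)$ be the $j$-th elementary symmetric function of the eigenvalues
$\lambda_1\ge\dots\ge\lambda_n$ of a Hermitian matrix $A$. Put
$\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$ and $F=\sigma_k^{1/k}$. For $(1,1)$-forms,
eigenvalues are taken with respect to the metric in use. The function $F$ is concave,
homogeneous and superadditive on $\overline\Gamma_k$. At a diagonal $A\in\Gamma_k$ let
$F^{i\bar i}>0$ be its derivatives and $\cF=\sum F^{i\bar i}$. The inequalities of
G\aa rding, Newton and Maclaurin give
\begin{gather}
\sum F^{i\bar i}\lambda_i=F(A),\qquad
\sum F^{i\bar i}B_{i\bar i}\ge F(B)\ \ (B\in\overline\Gamma_k),\qquad
F(B)\ge(\det B)^{1/n}\ \ (B\ge0),\label{gard}\\
F\le\sigma_1,\qquad |A|\le\sigma_1,\qquad
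\cF\ge\max\{1,\ c(\lambda_1/F)^{1/(k-1)}\}.\label{mac}
\end{gather}
Let $\mathcal A$ be the set of $a\in\mathbb R^n$ such that $a_1\ge\dots\ge a_n\ge0$,
$\sum a_l=1$, and $a\cdot A:=\sum a_lA_{l\bar l}\ge0$ for all $A\in\overline\Gamma_k$.
After reordering, $(F^{l\bar l}/\cF)$ belongs to $\mathcal A$.

\begin{lemma}\label{alg}
There are $\alpha\in(0,1)$ and $C$ such that
$-\lambda_n(A)\le C|A|^{1-\alpha}(a_n|A|+a\cdot A)^\alpha$ for all $a\in\mathcal A$ and
$A\in\overline\Gamma_k$.
\end{lemma}

\begin{proof}
We apply the \L ojasiewicz inequality on the compact semialgebraic set where $|A|=1$. It
suffices to show that $a_n=a\cdot A=0$ implies $A\ge0$. In this case $a$ supports
$\Gamma_k$ at $A$, so $\sigma_k(A)=0$. Write $\lambda|i$ for $\lambda$ with $\lambda_i$
deleted. If all $\sigma_{k-1}(\lambda|i)$ were positive, $\p\Gamma_k$ would be smooth at
$A$ with positive definite normal, contradicting $a_n=0$. So $\sigma_{k-1}(\lambda|i)=0$
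for some $i$, and then $\sigma_k(\lambda|i)=0$. If two consecutive coefficients of a real
rooted polynomial vanish, so do all later ones. Hence $\sigma_j(\lambda|i)=0$ for $j\ge k-1$
and $\sigma_j(\lambda)=0$ for $j\ge k$. Thus all $\sigma_j(\lambda)$ are nonnegative, and
$A\ge0$.
\end{proof}

\subsection{Resolution and barriers}
Fix a proper analytic subset $Z\supset X_\sing$ and put $M=X\setminus Z$. We may assume
$Z\ne\emptyset$, by \cite{Sz,KN}. Hironaka's theorem gives a composition of blow-ups
$\pi:Y\to X$, isomorphic over $M$, such that $Y$ is smooth and $\pi^{-1}(Z)$ is a divisor.
We regard $M$ as an open subset of $Y$ and omit $\pi^*$. It is standard that there is a
function $\rho=\sum \alpha_l\log|s_l|^2-C\le-1$, where $\alpha_l>0$ and the sections $s_l$
define the components of $\pi^{-1}(Z)$, such that
\[
\omega_Y=\omega+dd^c\rho
\]
extends from $M$ to a Hermitian metric on $Y$. The Jacobian minors of $\pi$ have no common
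zero in $M$, so $\omega\ge ce^{C\rho}\omega_Y$. Likewise $\dist(\cdot,Z)\ge ce^{C\rho}$.

After multiplying $\omega$ by a constant we have $\chi-\omega\in\overline\Gamma_k$. Fix
$A_0$ with $\chi\le A_0\omega$. For $0\le\e\le1$ put
\[
\omega_\e=\omega+\e\omega_Y,\qquad \chi_\e=\chi+A_0\e\omega_Y .
\]
Until the end of Section 4, $F$ and $\Gamma_k$ refer to $\omega_\e$. Since
$\chi_\e(\xi)/\omega_\e(\xi)\ge\chi(\xi)/\omega(\xi)$, the min-max principle gives
$\chi_\e-\omega_\e\in\overline\Gamma_k$. Also $\chi_\e\le A_0\omega_\e$, so
$|\chi_\e|_{\omega_\e}\le C$.

We shall use the following result of \cite{CKNS} and \cite{K}.
\begin{quote}
(K) If $q>1$ and $G$ is smooth and positive on a closed ball in $\C^n$, there is a smooth
psh function $w$ on the ball with $\det(w_{i\bar j})=G$ and $|w|\le C\|G\|_{L^q}^{1/n}$.
Here $C$ depends only on $q$ and the ball.
\end{quote}
For $h\ge0$ on $M$ set $[h]_q=\|h^n\omega_\e^n/\omega_Y^n\|^{1/n}_{L^q(\omega_Y^n)}$.
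When $\e=0$ and $q=kp/n$ we have $[e^{f/k}]_q\le C\|e^f\|_{L^p(\omega^n)}^{1/k}$.

\begin{lemma}\label{barrier}
For $q>1$ there is $c_q>0$, independent of $\e$, with the following property. If
$h:M\to[0,\infty)$ is upper semicontinuous and $[h]_q\le1$, there is $\phi\in C^\infty(M)$
with $0\le\phi\le1$ such that $\phi_\delta=\phi+\delta\rho$ satisfies, for
$0\le\delta\le\frac12$,
\[
\omega_\e+dd^c\phi_\delta>0,\qquad
F(\chi_\e+dd^c\phi_\delta)\ge F(\omega_\e+dd^c\phi_\delta)\ge c_qh .
\]
\end{lemma}

\begin{proof}
Fix $1<q'<q$, and let $\widetilde\max$ be a regularized maximum which equals the maximum
when its arguments differ by at least $1$.

Let $G>0$ be smooth on $Y$ with $\|G\|_{L^{q'}}\le2$. On a coordinate ball, (K) gives a psh
function $0\le v\le1$ with $(dd^cv)^n\ge cG\omega_Y^n$. If $\zeta$ is a cutoff equal to $1$
on a smaller ball, then $\widetilde\max(v+4\zeta-2,0)$ extends by zero, equals $v+2$ on the
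smaller ball, and has $dd^c\ge-C\omega_Y$. A small multiple of the sum over a finite cover
is a function $w\in C^\infty(Y)$ with
\begin{equation}\label{w}
0\le w\le1,\qquad dd^cw\ge-\tfrac12\omega_Y,\qquad(\omega_Y+dd^cw)^n\ge cG\omega_Y^n.
\end{equation}

Fix $\theta\in(0,1)$ so small that $g=c\,e^{-n\theta\rho}h^n\omega_\e^n/\omega_Y^n$ has
$L^{q'}$ norm at most $1$, for a uniform $c$. Take $T_0=0$ and $T_l\uparrow\infty$, with
$T_1$ large, so that $g$ has norm at most $2^{-nl}$ on the compact set
$K_l=\{-T_{l+1}\le\rho\le-T_l\}$. Let $w_l$ satisfy \eqref{w} for a function $G$ with
$G\ge2^{nl}g$ on $K_l$. Put
\[
w=\tfrac12w_0+\sum_{l\ge1}2^{-l-1}\,\widetilde\max(w_l,\,4+8\rho/T_l).
\]
The $l$-th maximum equals $w_l$ near $K_l$, and equals $4+8\rho/T_l$ where
$\rho\ge-T_l/8$. So $w$ is smooth on $M$, $0\le w\le5$, $dd^cw\ge-\frac12\omega_Y$, and
$(\omega_Y+dd^cw)^n\ge cg\,\omega_Y^n$. For $\phi=\frac12e^{\theta(\rho+w-5)}$ we obtain
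\[
\omega_\e+dd^c\phi_\delta\ge\tfrac12\omega+dd^c\phi\ge\theta\phi\,(\omega_Y+dd^cw).
\]
As $\phi\ge ce^{\theta\rho}$, the lemma follows from \eqref{gard}.
\end{proof}

\section{Zero order estimate}

In this section $u\in C^\infty(M)$ is bounded, $h\in C^\infty(M)$ is positive, and
\begin{equation}\label{eqe}
F(\chi_\e+dd^cu)=e^{b/k}h,\qquad \chi_\e+dd^cu\in\Gamma_k,\qquad\sup_Mu=0 .
\end{equation}

\begin{theorem}\label{C0}
Fix $q>1$, $H>0$ and a compact set $K\subset M$. All solutions of \eqref{eqe} with
$0\le\e\le1$, $[h]_q\le H$ and $\int_Kh\,\omega_Y^n\ge1/H$ satisfy $|u|+|b|\le C$. Those
with $\e=0$ form a relatively compact set for uniform convergence on $M$.
\end{theorem}

\begin{proof}
For $\delta>0$ the functions $\phi_\delta$ of Lemma \ref{barrier} tend to $-\infty$ at $Z$,
so the extrema below are attained in $M$. Fix $1<q'<q$. By H\"older's inequality,
$[1_S]_{q'}$ and $[h1_S]_{q'}$ tend to zero uniformly with the $\omega_Y$-volume of $S$.

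Apply the lemma to $h/H$. At a minimum of $u-\phi_\delta$ we get $e^{b/k}\ge c_q/H$.

Next, $\Delta u\ge-nA_0$, where $\Delta=\operatorname{tr}_{\omega_\e}dd^c$. Apply the lemma
to a large multiple of $1_{\{\rho\le-T\}}$, with $T$ large. This gives
$\Delta\phi_\delta>nA_0$ on $\{\rho\le-T\}$, so $u+\phi_\delta$ has its maximum elsewhere.
Letting $\delta\to0$ we find $\sup_{\{\rho\ge-T\}}u\ge-1$. Since $M$ is connected, the weak
Harnack inequality bounds $u$ in $L^1_{\rm loc}(M)$. Then $\Delta u$ is bounded in
$L^1_{\rm loc}(M)$ too, and the solutions are relatively compact in $L^1_{\rm loc}(M)$.
Integrating $e^{b/k}h\le nA_0+\Delta u$ over $K$ gives $b\le C$.

Let $0<\eta\le1$, and let $u'$ be smooth and bounded with $\chi_\e+dd^cu'\in\Gamma_k$. If
$S\subset M$ is closed and its volume is small in terms of $\eta$, then
\begin{equation}\label{stab}
\inf_M\,(u-(1-\eta)u')\ge\inf_{M\setminus S}\,(u-(1-\eta)u')-\eta .
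\end{equation}
Indeed, the lemma gives $\phi$ with $\eta F(\chi_\e+dd^c\phi_\delta)>e^{b/k}h$ on $S$. By
superadditivity, $u-(1-\eta)u'-\eta\phi_\delta$ has no minimum in $S$, and we let
$\delta\to0$.

Taking $\eta=1$ and $S=\{u\le-t\}$, with $t$ large, gives $u\ge-t-1$. If $u,u'$ are two
solutions with $\e=0$ which are close in $L^1$, take $S=\{u\le u'-\eta\}$ to get
$u\ge u'-C\eta$. So a sequence of solutions converging in $L^1$ converges uniformly.
\end{proof}

Let $\e=0$ and $[h]_q<\infty$. Then $[\,|\rho|h\,]_{q'}<\infty$, and Lemma \ref{barrier}
gives a function $\phi$ with
\begin{equation}\label{strict}
F(\chi+dd^c\phi_\delta)\ge c\,|\rho|\,h,\qquad0\le\delta\le\tfrac12 .
\end{equation}

\begin{lemma}\label{unique}
If $\e=0$ and $[h]_q<\infty$, then \eqref{eqe} has at most one solution $(u,b)$ with $u$
bounded.
\end{lemma}

\begin{proof}
Let $(u',b')$ be another, with $b'\ge b$, and let $L$ be the linearized operator at $u$. By
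\eqref{gard}, $L(u'-u)\ge0$. By \eqref{strict}, $L(\phi_{1/2}-u)>0$ outside a compact set
$K\subset M$. So $u'-u+\eta(\phi_{1/2}-u)$ has its maximum in $K$ for every $\eta>0$. Hence
$u'-u$ attains its supremum in $K$, and it is constant by the strong maximum principle.
\end{proof}

\section{Second order estimate}

Let $h$ be as in Theorem \ref{general}(b). Take a smooth function
$\zeta_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
$h_j=1+\zeta_0(\rho+j)(h-1)$, and choose $\e_j\downarrow0$ with $\omega_{\e_j}\le2\omega$
on $\{\rho\ge-j\}$. By \cite{Sz} (or \cite{Z} if $\chi_\e=\omega_\e$), equation \eqref{eqe}
with data $\e_j,h_j$ has a solution $u_j\in C^\infty(Y)$. Theorem \ref{C0} applies uniformly
for large $j$.

We drop the index $j$ and absorb $e^{b/k}$ into $h$. Let $g$ be the metric $\omega_\e$, and
$\nabla,T,R$ its Chern connection, torsion and curvature. The first two arguments of $R$ are
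those of the $2$-form. A quantity is \emph{moderate} if it is at most $Ce^{-C\rho}$,
uniformly in $j$. The norms of $T$, $R$, $h$, $\p h$, $dd^ch$ and of the first two covariant
derivatives of $\chi_\e$ are moderate.

\begin{theorem}\label{C2}
The quantity $|\p u|_g^2+|dd^cu|_g$ is moderate.
\end{theorem}

The following weight takes the place of a lower bound for $R$.

\begin{lemma}\label{weight}
There are a uniform constant $C_1$ and $\psi\in C^\infty(M)$, with $C\rho\le\psi\le\rho$ and
$|\p\psi|$ moderate, such that $\Xi=C_1\omega_\e+dd^c\psi$ satisfies
\[
\Xi(\xi)\ge|T(\xi,\cdot)|^2+\max\{0,-R(\xi,\bar\xi,\eta,\bar\eta)\}
\qquad\text{whenever }|\eta|_g=1 .
\]
\end{lemma}

\begin{proof}
Locally $\xi\mapsto(d\pi(\xi),\xi)$ embeds $(TY,g)$ isometrically in $\C^N\oplus TY$, with
the ambient metric on the first factor and $\e\omega_Y$ on the second. Curvature decreases
in holomorphic subbundles, so $R(\xi,\bar\xi,\eta,\bar\eta)\le C\omega_Y(\xi)$. Summing over
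the other vectors of a unitary basis containing $\eta$ gives
$R(\xi,\bar\xi,\eta,\bar\eta)\ge\Ric(\omega_\e)(\xi)-C\omega_Y(\xi)$. From
$\p\omega_\e=\p\omega+\e\p\omega_Y$ we get $|T(\xi,\cdot)|^2\le C\omega_Y(\xi)$. Now take
$\psi=\log(\omega_\e^n/\omega_Y^n)+C_1\rho$. Then
$\Xi\ge C_1\omega_Y+\Ric(\omega_Y)-\Ric(\omega_\e)$, and a large $C_1$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C2}]
For a large constant $B$ put
\[
K=1+\sup_Me^{B\psi}|\p u|^2,\qquad P=Ke^{-B\psi},\qquad V=|\p u|^2/P\le1 .
\]
Only finitely many moderate quantities occur below, and they do not involve $B$. Since
$P\ge e^{-B\rho}$ and $\rho\le-1$, we can assume that each of them is at most $P^{1/4}/B$.

\emph{Step 1: the largest eigenvalue $\lambda_1$ of $W=\chi_\e+dd^cu$ is at most a uniform
multiple of $P$.} Consider
\[
\log\lambda_1+B\psi+\varphi(V)+\zeta(u),\qquad
\varphi(V)=-\tfrac14\log(2-V),\quad\zeta(u)=-Au+\tfrac12u^2 .
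\]
Here $\frac18\le\varphi'\le\frac14$ and $\varphi''=4(\varphi')^2$. The maximum is attained
at some $x_0\in M$. As $\varphi$ and $\zeta$ are bounded, it suffices to exclude
$\lambda_1\ge\Lambda P$ at $x_0$, for a large uniform $\Lambda$. Assume this inequality.

Choose holomorphic coordinates such that at $x_0$ we have $g_{i\bar j}=\delta_{ij}$, $W$ is
diagonal with $W_{1\bar1}=\lambda_1$, and $\p_1g_{i\bar j}=0$. The last condition is
achieved by a quadratic change of coordinates, and it gives $\p_ig_{1\bar p}=T_{i1\bar p}$.
Replacing $\lambda_1$ by $W_{1\bar1}/g_{1\bar1}$ preserves the local maximum. Let
$L=\sum F^{i\bar i}\p_i\p_{\bar i}$, $w_i=\p_iW_{1\bar1}/\lambda_1$, and
\[
\cG=\frac1P\sum F^{i\bar i}\lambda_i^2,\qquad \cH=\sum F^{i\bar i}|u_i|^2,\qquad
\cX=\sum F^{i\bar i}\Xi_{i\bar i}.
\]
In this step $C$ is independent of $A,B,\Lambda$. We write $\mathcal E$ for any term bounded
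by $C_{A,B}\Lambda^{-1/(k-1)}(\cF+\cG+\cH)$. By \eqref{mac} and the Cauchy--Schwarz
inequality, the terms
\begin{equation}\label{small}
h,\qquad PF^{1\bar1},\qquad
\sum F^{i\bar i}\,\frac{|\lambda_i|+1}{\lambda_1}\,(P^{1/2}+|u_i|^2)
\end{equation}
are of this kind.

Differentiate the equation by $\p_1\p_{\bar1}$. Since $\p_1g=0$ at $x_0$, concavity and the
formula for the second derivatives of a spectral function give
\[
\sum F^{i\bar i}\p_1\p_{\bar1}W_{i\bar i}\ge h_{1\bar1}
-\sum F^{i\bar i}\lambda_iR_{1\bar1i\bar i}
+\sum_{\lambda_i\le\lambda_1/2}\frac{F^{i\bar i}-F^{1\bar1}}{\lambda_1-\lambda_i}
|\p_1W_{i\bar1}|^2 .
\]
The differences $\p_1\p_{\bar1}W_{i\bar i}-\p_i\p_{\bar i}W_{1\bar1}$ and
$\p_1W_{i\bar1}-\p_iW_{1\bar1}$ do not involve $u$, and they are moderate. Moreover
\[
-\p_i\p_{\bar i}\log g_{1\bar1}=R_{i\bar i1\bar1}-\sum_{p\ne1}|T_{i1\bar p}|^2
\ge-\Xi_{i\bar i}.
\]
Let $\gamma_i$ be the minimum of $F^{i\bar i}$ and
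$\lambda_1(F^{i\bar i}-F^{1\bar1})/(\lambda_1-\lambda_i)$ if $\lambda_i\le\lambda_1/2$, and
let $\gamma_i=0$ otherwise. Using
$|\p_1W_{i\bar1}/\lambda_1|^2\ge|w_i|^2-(|w_i|^2+P^{1/2})/\lambda_1$, we obtain
\[
L\log\frac{W_{1\bar1}}{g_{1\bar1}}\ge-\sum d_i|w_i|^2-\cX-\mathcal E,
\qquad d_i=F^{i\bar i}-\gamma_i+\frac{F^{i\bar i}}{\lambda_1}.
\]
In both cases $d_i\le2F^{i\bar i}$ and
$d_i\le2F^{1\bar1}+2F^{i\bar i}(|\lambda_i|+1)/\lambda_1$. The first order condition at
$x_0$ reads $w_i=T_{i1\bar1}-B\psi_i-\zeta'u_i-\varphi'V_i$, so
$|w_i|^2\le2(\varphi')^2|V_i|^2+C_{A,B}(P^{1/2}+|u_i|^2)$. With \eqref{small} this gives
\begin{equation}\label{e1}
L\log\frac{W_{1\bar1}}{g_{1\bar1}}+\varphi''\sum F^{i\bar i}|V_i|^2\ge-\cX-\mathcal E .
\end{equation}

Next apply the Bochner formula to the section $\p u$ of $T^*M$, with the metric $g^{-1}/P$.
Dropping a nonnegative term and using Lemma \ref{weight}, we get
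\[
LV\ge\frac1P\sum_{i,p}F^{i\bar i}\Bigl(|u_{p\bar i}|^2
+2\operatorname{Re}\bigl((\nabla_iu_{p\bar i}+B\psi_iu_{p\bar i})u_{\bar p}\bigr)\Bigr)
+V(BL\psi-\cX).
\]
Here $u_{p\bar i}=\lambda_i\delta_{pi}+O(1)$ and $L\psi=\cX-C_1\cF$. Also
$\nabla_iu_{p\bar i}=\nabla_pu_{i\bar i}-T_{ip}^qu_{q\bar i}$, and the differentiated
equation gives $|\sum_iF^{i\bar i}\nabla_pu_{i\bar i}|\le P^{1/4}\cF$. Finally
$B|\psi_i|\le P^{1/4}$ and $P$ is large. The Cauchy--Schwarz inequality now yields
\begin{equation}\label{e2}
LV\ge\tfrac14\cG-\cH-C\cX-(C+BC_1)\cF .
\end{equation}
Since $\chi_\e-\omega_\e\in\overline\Gamma_k$ we have $Lu\le h-\cF$, so
$L\zeta(u)\ge A\cF+\cH-\mathcal E$. Adding this to \eqref{e1} and \eqref{e2} with their
coefficients, we find at $x_0$
\[
0\ge\tfrac1{32}\cG+\tfrac34\cH+(B-C)\cX+(A-2BC_1-C)\cF-\mathcal E .
\]
This is false if we choose $B$, then $A$, then $\Lambda$ large.

\emph{Step 2: $K$ is bounded.} Suppose $K\to\infty$ along a subsequence. Let $x_j$ maximize
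$e^{B\psi}|\p u|^2$, and put $r_j=P(x_j)^{-1/2}$. Take a chart from a fixed finite atlas of
$Y$, center it at $x_j$, make $g(x_j)$ standard by a linear map, and dilate by $1/r_j$. Each
moderate quantity at $x_j$, multiplied by $r_j$, tends to zero. Hence every fixed ball in
the new coordinates eventually lies in $M$. On it $r_j^{-2}g$ tends to the Euclidean metric,
$P/P(x_j)\to1$, and $\chi_\e$ and $r_j^2h$ tend to zero.

By Theorem \ref{C0} and Step 1, the functions $u_j$ and their gradients and complex Hessians
are bounded on these balls, by a constant independent of the radius. A subsequence converges
in $C^{1,1/2}_{\rm loc}(\C^n)$ to a bounded function $v$ with bounded gradient and
$|\p v(0)|=1$. It solves $dd^cv\in\p\Gamma_k$ in the viscosity sense. The Liouville theorem
of \cite{DK}, in the form given in \cite{Sz}, says that such a function is constant. This is
a contradiction.
\end{proof}

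On compact subsets of $M$ the equations for $u_j$ are now uniformly elliptic. The
$C^{2,\alpha}$ estimate of \cite{TWWY} and Schauder theory give a subsequence converging
smoothly on $M$. The limit is bounded, and after adding a constant it solves \eqref{eq}.
With Lemma \ref{unique}, this proves Theorem \ref{general}(b) except for continuity.

\section{Potentials on analytic sets}

This section is local. Let $X\ni0$ be a locally irreducible closed analytic subset of the
ball $B_4\subset\C^N$, of pure dimension $n<N$. Let $Z\supset X_\sing$ be nowhere dense in
$X$ and defined by holomorphic functions $g_l$, with $\rho_0=\log\sum|g_l|^2<-1$. Put
$M=X\setminus Z$ and $\beta=dd^c|z|^2$. Now $\nabla$ and $\Delta$ refer to $\beta|_M$. For a
bounded function $v$ on $M$, let $v^*(x)$ and $v_*(x)$ be its upper and lower limits at
$x\in X$. We use the standard properties of analytic sets and Lelong numbers in \cite{Ch,D}.

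\subsection{The mean value formula}
Let $w$ be smooth, bounded and subharmonic on $M$, or on its intersection with a ball. The
psh function $-\log(-\rho_0)$ has locally integrable $dd^c$ on $X$. So, as $T\to\infty$, the
gradient and $dd^c$ of the cutoff $\zeta_0(T-\log(-\rho_0))$ tend to zero in
$L^1_{\rm loc}(X)$. It follows that $\Delta w$ is locally integrable on $X$ and that we may
integrate by parts across $Z$. If also $|dd^cw|\le C\Delta w$, then
$dd^cw\wedge[X]=dd^c(w[X])$ is a closed current of order zero. Put
\[
I(w;y,t)=\frac1{(2\pi t^2)^{n}}\int_{M\cap B(y,t)}w\,\beta^n,\qquad
E(w;y,t)=\frac1{t^{2n-2}}\int_{M\cap B(y,t)}dd^cw\wedge\beta^{n-1}.
\]
The monotonicity formula for minimal varieties \cite[\S17]{Si} reads
\begin{multline}\label{mono}
I(w;y,t_2)-I(w;y,t_1)=\int_{t_1<|x-y|<t_2}w\,d\sigma_y\\
+c_n\int_{t_1}^{t_2}\frac{dt}{t^{2n+1}}\int_{M\cap B(y,t)}(t^2-|x-y|^2)\,
dd^cw\wedge\beta^{n-1}.
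\end{multline}
Here $\sigma_y$ is a positive measure, whose mass is found by taking $w=1$. The last term
lies between $c\int_{t_1}^{t_2}E(w;y,t/2)\,dt/t$ and $C\int_{t_1}^{t_2}E(w;y,t)\,dt/t$.

\subsection{The conormal potential}
Fix a cutoff $\zeta$ supported in $B_3$ and equal to $1$ on $B_2$. For $0<s\le\frac12$ put
\[
G^0_s=\log(|z|^2+s^2),\qquad G_s^d=-\tfrac1d(|z|^2+s^2)^{-d}\ \ (d\ge1),\qquad
\gamma_s=dd^cG^0_s .
\]
A direct calculation gives $dd^cG_s^d\wedge\beta^d=\gamma_s^{d+1}$ and
$s^2(|z|^2+s^2)^{-2}\beta\le\gamma_s\le(|z|^2+s^2)^{-1}\beta$. The Skoda potential of a closed
real current $S$ of order zero and bidimension $(d,d)$ is the smooth function
\[
U_s[S](y)=\int\zeta(x)\,G_s^d(x-y)\,S\wedge\beta^d .
\]
Let $\iota_\xi$ denote contraction with $\xi$ and $\bar\xi$, normalized by
$\iota_\xi\alpha=\alpha(\xi)$ on $(1,1)$-forms. For $y\in B_1$,
\begin{equation}\label{skoda}
dd^cU_s[S](\xi)=\int\zeta\,S\wedge\iota_\xi\gamma_s^{d+1}(x-y)
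+O\bigl(\|S\|(B_3)\,|\xi|^2\bigr).
\end{equation}
To see this, write $U_s[S]$ as the direct image, under $(x,y)\mapsto y$, of $\zeta S$ wedged
with the pull-back of $G_s^d\beta^d$ by $x-y$. Direct image commutes with $dd^c$, and the
terms containing derivatives of $\zeta$ are supported where $|x-y|\ge1$.

Let $\mathbb P$ be the space of linear hyperplanes of $\C^N$, with Fubini--Study form
$\omega_{FS}$ of degree one. The conormal variety $\mathcal C\subset B_4\times\mathbb P$ is
the closure of $\{(x,H):x\in X_\reg,\ T_xX\subset H\}$. It is analytic of pure dimension
$N-1$. For $0\le d\le n$ let $S_d$ be the direct image of
$[\mathcal C]\wedge\omega_{FS}^{N-1-d}$ in $B_4$. It is a closed positive current of
bidimension $(d,d)$, and $S_n=[X]$. The ratios
\[
\nu_d(y,t)=(2\pi t^2)^{-d}\int_{B(y,t)}S_d\wedge\beta^d,\qquad \nu=\sum_{d=0}^n\nu_d,
\]
increase with $t$, and they are bounded for $y\in B_1$, $t\le2$. Define
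\[
\Phi_s(y)=\sum_{d=0}^n\kappa_dU_s[S_d](y)+C|y|^2,\qquad m(y,s)=s\,\p_s\Phi_s(y).
\]

\begin{lemma}\label{tilt}
For suitable constants $\kappa_d>0$ and $C$, the following hold for $y\in B_1$ and
$s\le\frac12$.
\begin{enumerate}
\item[(i)] $\Phi_s$ is psh. If $x\in M$ and $|x-y|\le s$, then at $y$
\[
dd^c\Phi_s(\xi)\ge c\,s^{-2}\dist(\xi,T_xX)^2\qquad\text{for all }\xi\in\C^N.
\]
\item[(ii)] $0\le m\le C$, $|\Phi_s|\le C\log(1/s)$ and $|d\Phi_s|\le C/s$. For
$1\le R\le1/s$,
\[
\nu(y,s/R)-CR^{-2}\le m(y,s)\le\nu(y,Rs)+CR^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The integrand in \eqref{skoda} is nonnegative for $S=S_d$, and $C|y|^2$ absorbs the
errors. Where $|x'-y|\le2s$ we have
$\iota_\xi\gamma_s^{d+1}\ge cs^{-2d-2}\iota_\xi\beta^{d+1}$. On a complex $d$-plane $\Pi$,
the form $\iota_\xi\beta^{d+1}$ equals $(d+1)\dist(\xi,\Pi)^2\beta^d$. At a generic point
$(x',H')$ of $\mathcal C$ the tangent space projects into $T_{x'}X\subset H'$. Therefore
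\[
dd^c\Phi_s(\xi)\ge\frac c{s^2}\int_{\mathcal C\cap\{|x'-y|\le2s\}}
\dist(\xi,H')^2\,(s^{-2}\beta+\omega_{FS})^{N-1}.
\]
Choose $H\supset T_xX$ with $\dist(\xi,H)=\dist(\xi,T_xX)$. Use as coordinates $(x'-x)/s$
and affine coordinates centered at $H$. In their unit ball, $\dist(\xi,H')$ is comparable to
the modulus of a holomorphic function. The mean value inequality on the analytic set
$\mathcal C$, whose constant is dimensional, bounds the integral below by $c\dist(\xi,H)^2$.

(ii) We have $s\p_sG_s^d=2s^2(|z|^2+s^2)^{-d-1}$. Integrating by parts in the radius,
\[
s\p_sU_s[S_d](y)=c_d\int_0^{1/s}\nu_d(y,st)\frac{t^{2d+1}\,dt}{(1+t^2)^{d+2}}+O(s^2).
\]
Choose $\kappa_d$ so that $\kappa_dc_dt^{2d+1}(1+t^2)^{-d-2}$ has integral $1$ on
$(0,\infty)$. This gives the bounds for $m$ and $\Phi_s$. The bound for $d\Phi_s$ follows
from $\nu_d\le C$ by summing over dyadic annuli.
\end{proof}

Let $y_i\in B_1$ and $s_i\to0$. By Helly's theorem, along a subsequence each
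$\nu_d(y_i,s_i^\theta)$ converges for all $\theta>0$ to a bounded nonincreasing function
$\bar\nu_d(\theta)$. We call $\bar\nu=\sum\bar\nu_d$ a \emph{profile} of $(y_i,s_i)$. By
Lemma \ref{tilt}(ii) and dominated convergence,
\begin{equation}\label{profile}
\frac{\Phi_{s_i^\theta}(y_i)}{\log s_i}\longrightarrow\int_0^\theta\bar\nu .
\end{equation}

\begin{lemma}\label{integer}
Each $\bar\nu_d$ takes integer values at its points of continuity.
\end{lemma}

\begin{proof}
Let $\theta$ be such a point and $r_i=s_i^\theta$. Then
$\nu_d(y_i,tr_i)\to\bar\nu_d(\theta)$ for every $t>0$. The images of $\mathcal C$ under
$(x,H)\mapsto((x-y_i)/r_i,H)$ have locally bounded volume, because $\nu\le C$. By Bishop's
theorem a subsequence converges to an analytic cycle $\mathcal C'$ with integer
multiplicities. So $\bar\nu_d(\theta)$ is the Lelong number at $0$ of the direct image of
$[\mathcal C']\wedge\omega_{FS}^{N-1-d}$. For $d=0$ this is the multiplicity of
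$\{0\}\times\mathbb P$ in $\mathcal C'$. For $d\ge1$, blow up $\{0\}\times\mathbb P$. The
exceptional divisor $\mathbb P^{N-1}\times\mathbb P$ cuts a compact cycle $D$ on the strict
transform of $\mathcal C'$. By the Poincar\'e--Lelong formula, the Lelong number is
$\int_D(\omega'_{FS})^{d-1}\wedge\omega_{FS}^{N-1-d}$, where $\omega_{FS}'$ is the
Fubini--Study form of the first factor. This is an intersection number.
\end{proof}

\subsection{A good scale}
The next lemma is the only place where local irreducibility is used. It says that a
subharmonic function which is almost maximal at one point is, at some scale, almost maximal
on all the nearby sheets of $X$.

\begin{lemma}\label{scale}
Let $v$ be smooth, bounded and subharmonic on $M$. Let $x_i,y_i\in M$ tend to $0$, with
$|x_i-y_i|\le s_i\to0$ and $v(x_i)\to v^*(0)$. Along a subsequence there are $\eta_i\to0$
and $r_i\to0$, $r_i\ge s_i$, such that $w_i=v^*(0)+2\eta_i-v$ is positive on
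$M\cap B(y_i,3r_i)$ and
\[
I(w_i;y_i,3r_i)\to0,\qquad \log(1/s_i)\,E(v;y_i,3r_i)\to0 .
\]
\end{lemma}

\begin{proof}
We pass to subsequences freely and write $\ell_i=\log(1/s_i)$. By Lemma \ref{integer},
$\bar\nu_n$ is constant on an interval $(0,\theta_0]$, with $\theta_0<1$. By
\cite[Theorem 6.10]{BM}, there is $\alpha_0\in(0,1)$ such that two points of $X\cap B_1$ at
small distance $t$ are joined in $X$ by a path of length at most $t^{\alpha_0}$. Put
$\theta_1=\alpha_0\theta_0/2$.

Choose $\eta_i\to0$, $\eta_i>0$, so that $w_i(x_i)\le3\eta_i$ and $\eta_i\le w_i\le C_0$ on
$B(y_i,s_i^{\theta_1/4})$. On this ball define
\[
W_i=\frac{\log(C_0/w_i)}{\log(C_0/\eta_i)}.
\]
Then $0\le W_i\le1$, $W_i(x_i)\to1$, and $\Delta W_i\ge\log(C_0/\eta_i)|\nabla W_i|^2$. By
\eqref{mono} there is $t_i\in[s_i^{\theta_1},s_i^{\theta_1/2}]$ with
$E(W_i;y_i,t_i)\le C/\ell_i$. On the rescaled set $X_i=(X-y_i)/t_i$ this gives
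\begin{equation}\label{energy}
\ell_i\int_{X_i\cap B_1}|\nabla W_i|^2\beta^n\longrightarrow0 .
\end{equation}
We claim that there are $\e>0$ and a constant $W_\infty$ with
\begin{equation}\label{poinc}
\int_{X_i\cap B_\e}|W_i-W_\infty|\,\beta^n\longrightarrow0 .
\end{equation}

\emph{Choice of a box.} By Bishop's theorem, $X_i$ converges to an analytic cycle
$X_\infty$. Choose an orthogonal projection $\pr:\C^N\to\C^n$ whose kernel meets both $X$
and $X_\infty$ in an isolated point at $0$. Near $0$, the map $\pr|_X$ is a branched
covering. Let $\Sigma$ be a hypersurface containing its branch locus and the image of $Z$.
The sets $\Sigma_i=(\Sigma-\pr y_i)/t_i$ converge to a hypersurface $\Sigma_\infty$, possibly
empty. Choose coordinates $(z',z_n)$ on $\C^n$ so that the $z_n$-axis lies neither in
$\Sigma$ nor in $\Sigma_\infty$. Then there is a box
$Q=Q'\times\mathbb S\times Q''\subset B_1$ centered at $0$, with $Q',Q''$ balls and
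$\mathbb S\subset\C$ a square, such that for large $i$ the map
$X_i\cap Q\to Q'\times\mathbb S$ is proper of bounded degree and
$\Sigma_i\cap(Q'\times\mathbb S)\subset Q'\times\frac12\mathbb S$.

Take $\e$ with $B_\e\subset Q$, and let $X_i^\circ$ be the connected component of
$X_i\cap Q$ through $0$. Since $s_i^{\alpha_0\theta_0}=o(t_i)$, it contains the rescaling of
$X\cap B(y_i,s_i^{\theta_0})$. By monotonicity its volume ratio in $B_\e$ is at least
$\nu_n(y_i,s_i^{\theta_0})$. The ratio of $X_i$ has the same limit. So the other components
have volume $o(1)$ in $B_\e$ and can be ignored. By local irreducibility, $X_i^\circ$ is
irreducible. Hence its part over $(Q'\times\mathbb S)\setminus\Sigma_i$ is a connected
covering space.

\emph{Slices.} Let $\mathfrak d$ be the discriminant of the reduced Weierstrass polynomial
of $\Sigma$ with respect to $z_n$. A negative power of $|\mathfrak d|$ is integrable. Hence
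there is $N_0$ such that, for $z'\in Q'$ outside a set of measure $o(1)$, the rescaled
discriminant is nonzero and the points of $\Sigma_i$ in $\{z'\}\times\mathbb S$ are
$t_i^{N_0}$-separated. Their number is bounded. We call them punctures, and we let $C_{z'}$
be the part of $X_i^\circ$ over the punctured square.

The curve $C_{z'}$ is connected, by a classical argument of Zariski. Indeed, off the zeros
of the discriminant, $(Q'\times\mathbb S)\setminus\Sigma_i$ is a fiber bundle with a section
$z_n=\mathrm{const}\notin\frac12\mathbb S$. Its fundamental group is generated by loops in a
fiber and loops in the section, and it maps onto that of
$(Q'\times\mathbb S)\setminus\Sigma_i$. There the loops in the section become trivial. So the
loops in a fiber act transitively on the sheets.

Take the Whitney decomposition of $\mathbb S$ relative to the punctures. Keep the squares
which meet the complement of the discs of radius $t_i^{N_0}/4$ about the punctures. There
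are $O(\ell_i)$ of them, and their lifts to $C_{z'}$ have connected union. Apply the
Poincar\'e inequality on slightly enlarged squares, and the Cauchy--Schwarz inequality along
chains of adjacent lifts. This gives a constant $c_i(z')\in[0,1]$ with
\[
\int_{C_{z'}}|W_i-c_i(z')|\,dA\le
C\Bigl(\ell_i\int_{C_{z'}}|\p_{z_n}W_i|^2dA\Bigr)^{1/2}+Ct_i^{2N_0},
\]
where $dA$ is area in the variable $z_n$. The integral over $z'$ of the energy on the right
is at most $C\int_{X_i\cap Q}|\nabla W_i|^2\beta^n$. So by \eqref{energy} the left side tends
to zero in $L^1(Q')$.

Now take one sheet over the product of $Q'$ with a small square outside $\frac12\mathbb S$.
The Poincar\'e inequality on this product shows that $c_i$ tends to a constant $W_\infty$ in
$L^1(Q')$. Thus $\int_{X_i^\circ}|W_i-W_\infty|\pr^*\beta^n\to0$. Over compact sets disjoint
from $\Sigma_\infty$, the Cauchy estimates make $\pr^*\beta^n$ comparable to $\beta^n$. The
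volume of $X_i$ over a small neighborhood of $\Sigma_\infty$ is small, because
$X_i\to X_\infty$. This proves \eqref{poinc}.

\emph{Conclusion.} Apply \eqref{mono} at $x_i$ to $(W_i-W_\infty)_+^3$. Since $s_i=o(t_i)$
and $W_i(x_i)\to1$, we get $W_\infty=1$. As $w_i=C_0(\eta_i/C_0)^{W_i}$, it follows that
$I(w_i;y_i,\e t_i)\to0$. The $\sigma_{y_i}$-mass of the annulus between the radii $\e t_i$
and $s_i^{\theta_1/4}$ tends to zero, because $\bar\nu_n$ is constant on $(0,\theta_0]$. So
\eqref{mono} for $-w_i$ gives
\[
I(w_i;y_i,t)+\int_{\e t_i}^{t}E(v;y_i,t'/2)\frac{dt'}{t'}\longrightarrow0
\]
uniformly for $\e t_i\le t\le s_i^{\theta_1/4}$. This interval has logarithmic length at
least $c\ell_i$, so it contains a suitable radius $3r_i$.
\end{proof}

\section{Continuity at singular points}

We keep the local setting of Section 5. Let $\omega$ be a Hermitian metric and $\chi$ a
smooth real $(1,1)$-form on $B_4$. Suppose that for every $y\in M$ we are given
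$a=a(y)\in\mathcal A$ and an $\omega$-unitary basis $e_l=e_l(y)$ of $T_yX$. No regularity in
$y$ is required. Write $Lw=\sum a_l\,dd^cw(e_l)$.

\begin{theorem}\label{comparison}
Let $u,v$ be smooth bounded functions on $M$, and let $c_0>0$. Suppose that on $M$
\[
\chi-c_0\omega+dd^cv\in\Gamma_k,\qquad \sum a_l\,(\chi+dd^cu)(e_l)\le0 .
\]
Then $v^*-u_*$ does not have a local maximum at $0$.
\end{theorem}

Suppose that it does. Subtract a small multiple of $|z|^2$ from $v$, make a linear change of
coordinates, dilate, and multiply $\omega$ by a constant. We can then assume that $0$ is the
only maximum point of $v^*-u_*$, and that $\omega$ is close to $\beta$ on $B_4$. Choose
$\tilde v=v+C|z|^2$ with $dd^c\tilde v\in\Gamma_k$. By \eqref{mac},
$|dd^c\tilde v|\le C\Delta\tilde v$, so Section 5 applies to $\tilde v$.

Call a sequence $(x_i,y_i,s_i)$, with $x_i,y_i\in M$, \emph{extremal} if
\[
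x_i,y_i\to0,\qquad|x_i-y_i|\le s_i\to0,\qquad v(x_i)\to v^*(0),\qquad u(y_i)\to u_*(0).
\]
Such sequences exist. We first compare tangent spaces. We then show that the two points of
an extremal sequence can be brought much closer together, almost without lowering $\Phi$.

\begin{lemma}\label{couple}
For $x\in M\cap B_3$ and $y\in M\cap B_1$ there is an $\omega$-unitary basis $e_l^x$ of
$T_xX$, Borel in $x$, such that $\tau(x,y)^2=\sum a_l|e_l^x-e_l|^2$ satisfies
\[
\tau(x,y)^2\le Cs^2(1+L\Phi_s(y))\qquad\text{whenever }|x-y|\le s\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
Let $\delta_l=|x-y|+\sum_{j\le l}\dist(e_j,T_xX)$. Apply the Gram--Schmidt process to the
projections of $e_1,e_2,\dots$ to $T_xX$ for as long as $\delta_l$ is below a small fixed
constant, and complete the basis arbitrarily. Then $|e_l^x-e_l|\le C\delta_l$ for all $l$.
Since the $a_l$ decrease, $\tau^2\le C|x-y|^2+C\sum a_l\dist(e_l,T_xX)^2$. Now use
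Lemma \ref{tilt}(i).
\end{proof}

\begin{lemma}\label{zoom}
Let $(x_i,y_i,s_i)$ be extremal and $\theta>1$. Along a subsequence there is an extremal
sequence $(x_i',y_i',s_i^\theta)$ with
\[
\Phi_{s_i^\theta}(y_i')\ge\Phi_{s_i^\theta}(y_i)-o(\log(1/s_i)).
\]
\end{lemma}

\begin{proof}
If $\tilde v$ were psh, $E(\tilde v;y,t)$ would be increasing in $t$. We shall find a point
$y$ at which enough of this monotonicity survives.

Let $r=r_i$ and $w=w_i$ be given by Lemma \ref{scale} for $\tilde v$, and put
$\ell=\log(1/s_i)$. We use the coordinate $z=(x-y_i)/r$ and keep the same vectors $e_l$ in
the definition of $L$. Then $Lu\le C$ still holds. Put
\[
E_0=\int_{M\cap B_3}dd^c\tilde v\wedge\beta^{n-1}=o(1/\ell),\qquad
\Theta=dd^c\tilde v/E_0,\qquad\mu=\Theta\wedge\beta^{n-1}\ \text{ on }M.
\]
Let $t_j=2^{-j}$ for $1\le j\le J$, where $J$ is the least index with $rt_J\le s_i^\theta$.
So $J\le C\ell$. Constants may depend on $\theta$ but not on $i$ or $j$. For
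$y\in M\cap B_1$ put
\[
Q(x)=\sum a_l(y)\,\Theta(e_l^x)\ge0,\qquad
\mu_j=\frac{\mu(B(y,t_j))}{t_j^{2n-2}},\qquad
Q_j=\frac1{t_j^{2n-2}}\int_{M\cap B(y,t_j)}Q\,\beta^n .
\]
Let $U_j=U_{t_j}[\Theta\wedge[X]]\le0$, formed in the coordinate $z$.

\emph{Step 1: there is a smooth function $\Psi$ on $\overline B_1$, with $|\Psi|\le C$,
such that on $M\cap B_1$}
\begin{equation}\label{Psi}
L\Psi\ge c\sum_{j=1}^J\Bigl(\frac{t_j^{-1/2}Q_j}{1+|U_j|}
+1_{\{\mu_j\ge1\}}\,a_nt_j^{-1/(2n)}\Bigr)-C .
\end{equation}
Put $\widehat\Phi_j(z)=\Phi_{rt_j}(y_i+rz)-\Phi_r(y_i)$. These functions are psh, and
$|\widehat\Phi_j|\le Cj$ by Lemma \ref{tilt}(ii). Lemma \ref{couple}, applied on dyadic
annuli, gives
\[
\frac{\tau(x,y)}{|x-y|^2+t_j^2}\le\frac C{t_j}\Bigl(1+\sum_{l\le j}L\widehat\Phi_l(y)\Bigr)
\qquad(x\in M\cap B_3).
\]
For $\xi\in T_xX$ we have $\Theta\wedge\iota_\xi\gamma_s^n=\Theta(\xi)\gamma_s^n$ on $T_xX$.
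In formula \eqref{skoda} for $LU_j$, replace $e_l$ by $e_l^x$. Since $|\Theta|\beta^n\le C\mu$,
we obtain
\begin{align*}
LU_j&\ge\int_M\zeta\,Q\,\gamma_{t_j}^n(x-y)
-C\int\frac{\zeta\,\tau(x,y)\,d\mu(x)}{(|x-y|^2+t_j^2)^n}-C\\
&\ge\frac{cQ_j}{t_j^2}-\frac{C|U_j|}{t_j}\Bigl(1+\sum_{l\le j}L\widehat\Phi_l\Bigr)-C .
\end{align*}
The function $-\log(1-U_j)$ is bounded by $Cj$, and
$L(-\log(1-U_j))\ge LU_j/(1+|U_j|)$.

Since $\mu(B_3)=1$, the set of $y$ with $\mu_j\ge1$ is covered by $Ct_j^{2-2n}$ balls of
radius $2t_j$. So its projection to any coordinate $n$-plane is covered by balls of total
measure at most $Ct_j^2$. Apply (K) with $q=2$ on each of these planes, to a function $G$ of
bounded $L^2$ norm which is at least $1/t_j$ on those balls. Let $\psi_j$ be the sum of the
pull-backs of the solutions. It is psh and $|\psi_j|\le C$. The pull-backs of the coordinate
volume forms add up to a multiple of $\beta^n$. Hence, where $\mu_j\ge1$, we have
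$(dd^c\psi_j)^n\ge ct_j^{-1}\beta^n$ on $T_yX$, and so $L\psi_j\ge c\,a_nt_j^{-1/n}$. For
large $C'$ the function
\[
\Psi=\sum_{j=1}^J\Bigl(-t_j^{3/2}\log(1-U_j)+C't_j^{1/2}\sum_{l\le j}\widehat\Phi_l
+t_j^{1/(2n)}\psi_j\Bigr)
\]
has the required properties.

\emph{Step 2: if $L\Psi(y)\le K$, then $\mu_j\le C_K$ at $y$ for all $j\le J$.} Let
$N_j=\max\{1,\mu_1,\dots,\mu_j\}$. Then $N_1\le C$ and $|U_j|\le CjN_j$. If $\mu_j<1$, then
$\mu_{j+1}\le4^{n-1}$. If $\mu_j\ge1$, then \eqref{Psi} gives
\[
a_n\le C_Kt_j^{1/(2n)},\qquad Q_j\le C_Kj\,t_j^{1/2}N_j .
\]
Apply the Lelong--Jensen formula to the closed current $\Theta\wedge[X]$; its proof uses
only Stokes' theorem. With Lemma \ref{alg} in the basis $e_l^x$, and H\"older's inequality,
it gives
\begin{align*}
\mu_{j+1}-\mu_j&=-\int_{M\cap\{t_{j+1}<|x-y|<t_j\}}\Theta\wedge(dd^c\log|x-y|^2)^{n-1}\\
&\le C\mu_j^{1-\alpha}(a_n\mu_j+Q_j)^\alpha\le C_K\bigl(j\,t_j^{1/(2n)}\bigr)^\alpha N_j .
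\end{align*}
The series $\sum(j\,t_j^{1/(2n)})^\alpha$ converges, so $N_J\le C_K$.

\emph{Step 3: choice of the points.} Fix $\kappa\in(0,1)$. Write $\Phi=\Phi_{s_i^\theta}$,
regarded as a function of $z$, so that $|\Phi|\le C\ell$. Minimize
\[
u+C_2|z|^2-\kappa^2\Psi-\kappa\,\Phi/\ell-\delta\rho_0
\]
over $M\cap\overline B_1$, where $0<\delta\le\kappa^2/|\rho_0(y_i)|$. For a large uniform
$C_2$, the minimum is attained at an interior point $y'$. Compare with the value at $y_i$,
and use $u(y')\ge u_*(0)-o(1)$. This gives
\[
u(y')\le u_*(0)+C\kappa+o(1),\qquad \Phi(y')/\ell\ge\Phi(y_i)/\ell-C\kappa-o(1),
\]
where $o(1)$ refers to $i\to\infty$ with $\kappa$ fixed. Since $\Phi$ and $\rho_0$ are psh,
we also have $L\Psi(y')\le C/\kappa^2$. By Step 2, $E(\tilde v;y',t)\le C_\kappa E_0$ for
$t_J\le t\le\frac12$. As $w>0$, formula \eqref{mono} gives
\[
I(w;y',t_J)\le I(w;y',\tfrac12)+C_\kappa E_0J\longrightarrow0 .
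\]
Volume ratios are at least $1$, so there is $x'\in M\cap B(y',t_J)$ with $w(x')\to0$. Thus
$v(x')\to v^*(0)$. Finally let $\kappa$ tend to zero sufficiently slowly as $i\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
Let $\m$ be the infimum of $\liminf\Phi_{s_i}(y_i)/\log s_i$ over all extremal sequences. It
is finite by Lemma \ref{tilt}(ii). If $\bar\nu$ is a profile of an extremal sequence, then
Lemma \ref{zoom} and \eqref{profile} give $\m\le\theta^{-1}\int_0^\theta\bar\nu$ for all
$\theta>1$. Since $\bar\nu$ is nonincreasing,
\begin{equation}\label{lower}
\text{every profile of an extremal sequence satisfies }\bar\nu\ge\m .
\end{equation}
By a diagonal argument there is an extremal sequence $(x_i,y_i,s_i)$ with
$\Phi_{s_i}(y_i)/\log s_i\to\m$. Its profiles satisfy $\int_0^1\bar\nu=\m$, so
$\bar\nu=\m$ on $(0,1)$. By Lemma \ref{integer}, $\m$ is an integer. We shall construct an
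extremal sequence which violates \eqref{lower}.

Put $\ell=\log(1/s_i)$ and $\e=C_3/\ell$, where $C_3=2(\osc u+\osc v+2)$. Let $K$ be a large
constant, fixed below, and let $0<\kappa\le1/(KC_3)$. For $x,y\in M\cap\overline B_{1/2}$
and $s_i\le s\le\frac12$ define
\begin{align*}
\mathcal J(x,y,s)={}&v(x)-u(y)-\e\frac{|x-y|^2}{s^2}-\e\log\frac s{s_i}\\
&+K\e\min\{\Phi_s(y)-\m\log s,\ \kappa\ell\}+\delta_i(\rho_0(x)+\rho_0(y)).
\end{align*}
Here $\delta_i>0$ is so small that $\delta_i(\rho_0(x_i)+\rho_0(y_i))\to0$. Then
$\mathcal J(x_i,y_i,s_i)\to v^*(0)-u_*(0)$. So for large $i$ a maximum point $(x,y,s)$
satisfies
\begin{equation}\label{maxpt}
s\le s_i^{1/2},\qquad|x-y|\le C\sqrt\ell\,s\le s^{1/2},\qquad
v(x)-u(y)\ge v^*(0)-u_*(0)-KC_3\kappa-o(1).
\end{equation}
The function $v^*-u_*$ is upper semicontinuous and has its only maximum at $0$. Hence $x$
and $y$ lie in any given neighborhood of $0$ once $\kappa$ is small and $i$ is large.

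We claim that for small $\kappa$ and large $i$,
\begin{equation}\label{alt}
\Phi_s(y)-\m\log s\ge\kappa\ell\qquad\text{or}\qquad m(y,s)<\m-\kappa .
\end{equation}
Otherwise $\mathcal J$ is smooth at the maximum point. There $s\p_s\mathcal J\le0$, which
gives
\[
2|x-y|^2/s^2\le1+K(\m-m(y,s))\le2 .
\]
So Lemma \ref{couple} applies with this $s$. Evaluate the complex Hessian of
$\mathcal J(\cdot,\cdot,s)$ on the vectors $(e_l^x,e_l)$ tangent to $M\times M$, and sum with
the weights $a_l(y)$. With $\tau=\tau(x,y)$ we get
\[
0\ge\sum a_l\,dd^cv(e_l^x)-Lu(y)-\e\tau^2/s^2+K\e L\Phi_s(y).
\]
By the hypotheses on $u$ and $v$, the first two terms add up to at least
\[
c_0-\sum a_l\bigl(\chi_x(e_l^x)-\chi_y(e_l)\bigr)\ge c_0-C(\tau+s).
\]
Since $s\le\e$, Lemma \ref{couple} yields
$c_0\le C_4\e(1+L\Phi_s(y))-K\e L\Phi_s(y)$, with $C_4$ independent of $K$. Take $K=C_4$.
Then $c_0\le C_4\e$, which is false for large $i$. This proves \eqref{alt}.

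Fix $\kappa$ and pass to a subsequence along which one alternative in \eqref{alt} holds and
the pairs $(y,s)$ have a profile $\bar\nu$. The first alternative gives
$\int_0^1\bar\nu\le\m-\kappa$, by \eqref{profile}. The second gives
$\bar\nu(\theta)\le\m-\kappa$ for $\theta>1$, by Lemma \ref{tilt}(ii). In both cases
$\bar\nu<\m$ on $(1,\infty)$. By Lemma \ref{integer}, $\bar\nu(2)\le\m-1$. So
$\nu(y,s^2)\le\m-\frac12$ for infinitely many $i$.

Now let $\kappa\to0$, and for each $\kappa$ choose one such $i$, sufficiently large. By
\eqref{maxpt}, the triples $(x,y,s^{1/2})$ form an extremal sequence. Each of its profiles
satisfies $\bar\nu(4)\le\m-\frac12$. This contradicts \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
We return to the compact space $X$. Let $u$ be the bounded solution from Section 4. At each
point of $M$ let $e_l$ be a unitary eigenbasis of $\chi+dd^cu$, and let
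$a_l=F^{l\bar l}/\cF$, arranged in decreasing order. Take $\phi$ from \eqref{strict}. For
$0<\eta<\frac12$ put
\[
v=(1-\eta)u,\qquad\hat u=\frac{u-\eta\phi}{1-\eta}.
\]
Then $\chi-\eta\omega+dd^cv\in\Gamma_k$. By \eqref{gard} and \eqref{strict},
\[
(1-\eta)\sum a_l\,(\chi+dd^c\hat u)(e_l)\le\frac h\cF\bigl(e^{b/k}-c\eta|\rho|\bigr),
\]
which is negative near $Z$. By Theorem \ref{comparison}, the upper semicontinuous function
$v^*-\hat u_*$ cannot attain its maximum on $Z$. So it attains it on $M$, where
$v-\hat u\le C\eta$. Therefore $u^*-u_*\le C\eta$ on all of $X$. Letting $\eta\to0$ shows
that $u$ extends continuously. This completes the proof of Theorem \ref{general}(b), and
hence of Theorem \ref{main}.

For (a), take $Z=X_\sing$ and smooth functions $f_j$ on $X$ with $e^{f_j}\to e^f$ in
$L^p(\omega^n)$. Theorem \ref{main} gives solutions $(u_j,b_j)$ with $u_j\in C^0(X)$. For
large $j$ they satisfy the hypotheses of Theorem \ref{C0} with fixed $q,H,K$. So a
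subsequence converges uniformly on $X$, with $b_j\to b$. The limit is a continuous weak
solution.
\end{proof}

\end{document}
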